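# A GENERAL EXPRESSION OF POLYNOMIAL LENGTH FOR THE $p^{th}$ CHERN FORM

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p$, the $p^{th}$ Chern form of a general linear connection is shown to have an expression of length $p^{O(1)}$, built from the curvature 2-form by sums of forms of equal degree, wedge products, and traces nested to bounded depth. The best previous bound was $p^{O(\log p)}$. Polynomial length is impossible if the only traces used are those of powers of the curvature. As a consequence of the construction, the elementary symmetric polynomials have homogeneous formulas of polynomial size in characteristic zero, which answers a question of Hrubeš and Yehudayoff.

This letter determines, up to the value of an exponent, how long a general expression for a Chern form has to be.

Let $\Omega$ be the curvature 2-form of a manifold with a general linear connection. By the classical Girard–Newton identities, the $p^{th}$ Chern form is

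$$c_{(p)}=\frac{i^p}{2^p\pi^p}\,\Omega_{[i_1}{}^{i_1}\wedge\dots\wedge\Omega_{i_p]}{}^{i_p}=\frac{i^p}{2^p\pi^p}\Big[\exp\sum_{j\ge1}\frac{(-1)^{j-1}}{j}\operatorname{tr}(\Omega^j)\Big]_p ,\tag{1}$$

where $[\ ]_p$ denotes the part of order $p$ in the curvature. Briggs$^{1,2}$ expanded Eq. (1) for $p\le14$. The expansion has one term for each partition of $p$, and thus 135 terms for $p=14$.

Parentheses can shorten it. Call *expression* anything built from $\Omega$ by rational multiples, sums of forms of equal degree, wedge products and traces, with scalar forms acting as multiples of the identity matrix. An example is

$$\operatorname{tr}\big(\Omega\wedge(\Omega-\operatorname{tr}\Omega)\wedge(2\Omega-\operatorname{tr}\Omega)\big)=3!\,(2\pi/i)^3c_{(3)} .\tag{2}$$

The *length* of an expression is the number of occurrences of $\Omega$. Intermediate results cannot be named and reused, as they are in Newton's recursion. An expression is *flat* if its only traces are the concomitants $\operatorname{tr}(\Omega^j)$ used by Briggs and $\Omega$ occurs only inside them.

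Hrubeš and Yehudayoff$^3$ obtained flat expressions of length $p^{O(\log p)}$ for the bracket in Eq. (1). They deduced that the elementary symmetric polynomial $e_k$ in $n$ variables has homogeneous formulas of size $k^{O(\log k)}n$, answering a question of Nisan and Wigderson.$^4$ They then asked whether $e_k$ in $2k$ variables has homogeneous formulas of polynomial size. Their construction is still the one quoted in recent work.$^5$

**Theorem 1.** *There is an absolute constant $C$ such that, for every $p\ge2$, the form $(2\pi/i)^pc_{(p)}$ has an expression of length at most $p^C$ whose traces are nested to depth at most $C$. The expression does not depend on the manifold or the connection. The same holds with arbitrary rational coefficients in place of $(-1)^{j-1}/j$ in Eq. (1), and hence for the Segre, Todd, $\hat A$ and $L$ forms.*

**Corollary.** *Over every field of characteristic zero, $e_k$ in $n$ variables has a homogeneous formula of size at most $(nk)^C$.*

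Such formulas cannot be multilinear, since multilinear homogeneous formulas need size $k^{\Omega(\log k)}n$ when $n\ge2k$.$^3$ Nor can the expressions of Theorem 1 be flat.

**Theorem 2.** *Every flat expression for $(2\pi/i)^pc_{(p)}$ that is valid for all connections has length at least $p^{(1-o(1))\log_2\log_2p}$.*

Theorem 2 adapts the monomial counting with which Fournier, Limaye, Srinivasan and Tavenas$^6$ proved the first superpolynomial lower bounds for weighted homogeneous formulas. Theorem 1 is the main result. The bounds are collected in Table 1.

### TABLE 1. LENGTHS OF GENERAL EXPRESSIONS FOR $c_{(p)}$

| KIND OF EXPRESSION | PREVIOUSLY | THIS LETTER |
|---|---|---|
| Fully expanded | $\exp\Theta(\sqrt p)$ | — |
| Flat | at most $p^{O(\log p)}$ | at least $p^{(1-o(1))\log_2\log_2p}$ |
| With nested traces | at most $p^{O(\log p)}$ | **at most $p^{O(1)}$** |
| In $2p$ Chern roots, without traces | at most $p^{O(\log p)}$ | **at most $p^{O(1)}$** |

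The idea is that a single factor $\operatorname{tr}(\Omega^j)$ contains $j$ copies of $\Omega$, which can be lent to the other factors to make up small differences of degree. Larger differences are first reduced by borrowing whole traces. This converts the problem of order $p$ into one of order $p^{\varepsilon}$ at polynomial cost, and induction finishes the proof.

## NOTATION

Let $\mathcal A=\mathbb Q[x_1,x_2,\dots]$, where $x_j$ has *weight* $j$, and let $z$ have weight 1. Let $\operatorname{Tr}:z\mathcal A[z]\to\mathcal A$ be the $\mathcal A$-linear map with $\operatorname{Tr}z^j=x_j$. Expressions are written in $z$, with $\operatorname{Tr}$ applied only to multiples of $z$. The substitution $z\mapsto\Omega$, $\operatorname{Tr}\mapsto\operatorname{tr}$ turns them into expressions for forms.

Write $[F]_w$ for the component of $F$ of weight $w$. Say that $F$ *lies in* an interval if the weights of all its nonzero components do. A *linear* element is a finite sum $f=\sum\gamma_jx_j$. It has *scale* $K$, a positive integer, if it lies in $[K,2K)$.

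A *formula* is a tree of binary sums and products, with rational scalars on its edges and variables of positive integer weights at its leaves. Its *size* is its number of leaves. It is *homogeneous* if the two inputs of every sum have equal weight.

Fix $p\ge2$. The *cost* of an expression is its length, with each $z$ that stands inside $d$ traces counted $p^d$ times. For $F\in\mathcal A$, let $|F|$ be the least number $\ge1$ such that every nonzero $[F]_w$ with $1\le w\le p$ has an expression of at most that cost. The same definition applies to power series. Put

$$L(p)=\max_{f\text{ linear}}|\exp f| .$$

The function $L$ is nondecreasing, and $L(p)\ge p$. Theorem 1 follows from the bound $L(p)\le p^C$.

Write $A\lesssim B$ for $A\le p^{O(1)}B$. All implied constants are absolute. Two rules are used throughout.

* **Sums and products.** $|F+G|\le|F|+|G|$ and $|FG|\le(p+1)(|F|+|G|)$. Deleting components of $F$ does not increase $|F|$.
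* **Interpolation** (the device of Ben-Or; see Ref. 3). If $F(\tau)$ has degree $p^{O(1)}$ in $\tau$, each of its coefficients is a rational combination of $p^{O(1)}$ of its values at rational $\tau$.

Repeated halving of $f^k$ with the first rule gives $L(p)\le p^{O(\log p)}$.

## THREE WAYS OF EQUALIZING WEIGHTS

**Lemma 1.** *Let $\varphi$ be a homogeneous formula of size $s$ and weight $v$, in variables of weights $a_l$. Let $X_l\in\mathcal A$ lie in $[0,a_l]$, and suppose that $F=\varphi(X)$ lies in $[v-K,v]$. If $f$ is linear with all weights at least $K$, then $|fF|\lesssim s\max|X_l|$.*

*Proof.* It suffices to express each nonzero $x_j[F]_w$ with $j\ge K$ and $j+w\le p$. Here $v-w\le j$, so $v\le p$. Replace $X_l$ by $\sum_a[X_l]_a(\tau z)^{a_l-a}$. This turns $\varphi$ into an expression with value $\sum_b[F]_b(\tau z)^{v-b}$. Interpolation isolates $[F]_wz^{v-w}$. Multiply by $z^{j-(v-w)}$ and apply $\operatorname{Tr}$. ∎

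The second device multiplies by copies of $f$ until a prescribed weight is first reached.

**Lemma 2.** *Let $f\ne0$ have scale $K$, and let $d\ge0$ be an integer. There is $W_d(\tau)\in\mathcal A[\tau]$, of degree at most $\lceil d/K\rceil$ in $\tau$ and lying in $[d,d+2K)$, such that $W_d(1/f)=1$. For rational $\tau$, $|W_d(\tau)|\lesssim\max_{k\le d/K}|f^k|$.*

*Proof.* Take $W_0=1$. For $d>0$, let $P_k$ be the part of $f^k$ of weight less than $d$, and put $W_d=\sum_{k\ge1}\tau^k(fP_{k-1}-P_k)$. The $k^{th}$ coefficient is the part of $fP_{k-1}$ of weight at least $d$. Since $P_0=1$, and $P_k=0$ for $k\ge d/K$, the sum telescopes to 1 at $\tau=1/f$. ∎

The third device is the one-dimensional rearrangement rule of Steinitz: take a heavy factor when behind and a light one when ahead. Let $U,V\in\mathcal A$ have no constant term and lie in a common interval of length $\delta$. Let $\mu$ be a point of that interval such that $U$ has weights $\ge\mu$ and $V$ has weights $\le\mu$. Define

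$$T_0=1,\qquad T_{r+1}(\tau)=\tau\,U\,T_r^-(\tau)+V\,T_r^+(\tau),\tag{3}$$

where $T_r^-$ is the part of $T_r$ of weight at most $r\mu$, and $T_r^+=T_r-T_r^-$.

**Lemma 3.** *$T_r$ lies in $[r\mu-\delta,r\mu+\delta]$, and $T_r(V/U)=V^r$ if $U\neq0$. For rational $\tau$, $|T_r(\tau)|\lesssim\max_{k\le r}(|U^k|+|V^k|)$.*

*Proof.* The first two claims follow from Eq. (3) by induction. For the third, assume $r\le p$. Take lists of weights $a_1,\dots,a_k$ of $U$ and $b_1,\dots,b_l$ of $V$, with $k+l=r$. The partial sums $\alpha_j$ of the $a_i-\mu$ and $\beta_j$ of the $\mu-b_i$ are nondecreasing. After using $k'$ and $l'$ entries of the two lists, the rule calls for $U$ exactly when $\alpha_{k'}\le\beta_{l'}$. It uses up precisely these lists if and only if

$$(k=0\ \text{ or }\ \alpha_{k-1}\le\beta_l)\quad\text{and}\quad(l=0\ \text{ or }\ \alpha_k>\beta_{l-1}).$$

Indeed, necessity follows by considering the last entry drawn from each list. Conversely, these inequalities prevent a call to an exhausted list while the other list is unfinished.

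The condition involves only $\alpha_{k-1},a_k,\beta_{l-1},b_l$. So, up to weight $p$, the coefficient of $\tau^k$ is a sum of $p^{O(1)}$ products $[U^{k-1}]_a[U]_{a'}[V^{l-1}]_b[V]_{b'}$, with the $U$ or $V$ factors omitted if $k=0$ or $l=0$. ∎

## TWO SPECIAL CASES

**Lemma 4.** *Let $N\ge12$. Let $f$ be linear, with all weights at least $K$, and lying in an interval of length $\Delta\le K/N$. Then $|f^m|\le p^{O(1+\log m/\log N)}$ for $m\ge1$.*

*Proof.* Put $R=\lfloor\sqrt{N/3}\rfloor\ge2$, so that $3R^2\Delta\le K$. Let $\lambda_\sigma$ be the maximum of $|f^m|$ over all such $f,\Delta,m$ with $m\Delta\le R^\sigma K$. We may assume $m\le p$. Lemma 1, applied to $f\cdot f^{m-1}$, gives $\lambda_0\lesssim1$. It remains to prove $\lambda_\sigma\lesssim\lambda_{\sigma-1}$, and for this we may assume $m\Delta>K$.

Put $k=m-1$, fix a weight $w$ of $f^k$, and let $\mu=w/k$. Write $f=u+v$, where $u$ has weights $>\mu$ and $v$ has weights $\le\mu$. Let $h_k(u,v)=\sum_ju^jv^{k-j}$. By interpolation, $f^k$ is a combination of $k+1$ polynomials $h_k(\xi u,v)$. Absorbing $\xi$ into $u$, it suffices to bound $|f\,[h_k]_w|$.

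Take $T_r=T_r(1)$ from Eq. (3), with $U=u$ and $V=v$. Since $h_j=uh_{j-1}+v^j=vh_{j-1}+u^j$, where $h_{-1}=0$,

$$T_rh_j=T_{r+1}h_{j-1}+T_r^-v^j+T_r^+u^j .$$

Put $b=\lfloor m/R\rfloor$. Iterating, and restarting the rule after every $b$ steps, gives

$$h_k=\sum_{\substack{\nu b+r+l=k\\0\le r<b}}T_b^{\,\nu}\,\big(T_r^-v^l+T_r^+u^l\big).\tag{4}$$

Lemma 3 gives $|T_r|\lesssim\lambda_{\sigma-1}$ for $r\le b$. Also $\nu\le2R$, and $T_b$ lies in an interval of length $2\Delta$. As $4R\Delta\le K$, Lemma 1 gives $|fT_b^{\,\nu}|\lesssim\lambda_{\sigma-1}$.

Only components of $u^l$ of weight at most $l\mu+3R\Delta$ contribute to weight $w=k\mu$ in Eq. (4). Write $u=u_1+u_2$, where $u_1$ is the part of weight at most $\mu+\Delta/R$. These components involve only the terms $u_1^{l-j}u_2^j$ with $j\le3R^2$. For such terms $|u_1^{l-j}|\le\lambda_{\sigma-1}$ and $|u_2^j|\le\lambda_0$. The powers $v^l$ are treated symmetrically. ∎

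The following identity extracts a large power from a product. Let $f_i$ have scale $K_i$, and let $\Gamma_i\in\mathbb Q[u]$ have degree at most $m$, for $1\le i\le\rho$. Given $y>0$, put $M_i=\lceil y/(2\rho K_i)\rceil$. Write $\Gamma_i=\Gamma_i^{0}+u^{M_i}\Gamma_i^{1}$ with $\deg\Gamma_i^0<M_i$. Then

$$\prod_i\Gamma_i(f_i)=\prod_i\Gamma_i^0(f_i)+\sum_if_i^{M_i}F_i,\qquad F_i=\Gamma_i^1(f_i)\prod_{j<i}\Gamma_j^0(f_j)\prod_{j>i}\Gamma_j(f_j).\tag{5}$$

The first product on the right has weights less than $y$. Each $F_i$ has the same shape as the left side, and vanishes unless $M_i\le m$.

**Lemma 5.** *If $|f_i^k|\le\lambda$ for all $i$ and all $k\le m$, then $\big|\prod_i\Gamma_i(f_i)\big|\lesssim\rho^{O(\log\rho)}\lambda$.*

*Proof.* Fix a weight $w\le p$ and apply Eq. (5) with $y=w$. It suffices to express $[f^MX_1\cdots X_\rho]_w$, where $f$ is one of the $f_i$, of scale $K$, and $M\le m$, $w\le2\rho KM$, $|X_j|\lesssim\lambda$.

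If $M\le4\rho$, put $D=K$ and set aside the factor $f^{M-1}$.

If $M>4\rho$, put $D=\lfloor MK/(2\rho)\rfloor$ and $X_j(\tau)=\sum_a[X_j]_aW_{d(a)}(\tau)$, where $0\le d(a)<D$ and $D$ divides $a+d(a)$. The product $\prod_jX_j(\tau)=\sum_k\Psi_k\tau^k$ has degree at most $M/2+\rho\le M-1$. By Lemma 2,

$$f^MX_1\cdots X_\rho=\sum_kf^{M-1-k}\cdot f\,\Psi_k ,$$

and the $\Psi_k$ are obtained by interpolation.

In both cases $w\le8\rho^2D$. After components of weight above $w$ are deleted, it remains to treat $f$ times a product of $\rho$ factors whose weights belong to the intervals $[aD,aD+2K)$ with $0\le a\le8\rho^2$.

Put $\eta=\lfloor K/\rho\rfloor+1$. Round each weight up, by at most $K/\rho$, to a number $aD+b\eta$ with $0\le b\le2\rho$. This cuts each factor into pieces. Regard each nonconstant piece as a variable carrying the rounded weight. Sums of at most $\rho$ rounded weights take $O(\rho^5)$ values. Repeated halving of the product therefore gives, for each total rounded weight, a homogeneous formula of size $\rho^{O(\log\rho)}$. The total rounding is at most $K$, so Lemma 1 applies. ∎

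## ELIMINATION OF TRACES

**Lemma 6.** *Let $F\in\mathcal A$, homogeneous of weight at most $p$, have an expression of cost $c$. Substitute $x_j\mapsto\sum_{i=1}^n\gamma_{ij}\xi_i^j$, with rational $\gamma_{ij}$ and variables $\xi_i$ of weight 1. Then the image of $F$ has a homogeneous formula of size at most $c^{1+\log_pn}$.*

*Proof.* Choose rationals $\theta_{i\tau}$ with $\sum_{\tau=1}^p\theta_{i\tau}\tau^j=\gamma_{ij}$ for $1\le j\le p$. After the substitution, $\operatorname{Tr}G(z)=\sum_{i,\tau}\theta_{i\tau}G(\tau\xi_i)$. Remove the traces in this way, starting with the innermost. A leaf inside $d$ traces is copied $(np)^d=(p^d)^{1+\log_pn}$ times. ∎

With all $\gamma_{ij}=1$, Lemma 6 derives the Corollary from $L(k)\le k^C$. It also supplies the smaller problem used in the induction.

**Lemma 7.** *Let $R\ge2$ and $1\le r,\rho\le R$. Let $\Pi_r$ be the part of degree $r$ of*

$$\Pi=\prod_{i=1}^\rho\Big(1+\sum_{a\ge0}Y_i^aB_{ia}\Big),$$

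*where all the variables $Y_i,B_{ia}$ have weight 1. Then $\Pi_r$ has a homogeneous formula of size $L(R)^{O(1)}$ and depth $O(\log^2R)$.*

*Proof.* Put $\beta_i(\tau)=\sum_{a<R}B_{ia}\tau^a$. For $j\le R$, the part of degree $j$ of $\log\Pi$ is a combination of coefficients of the polynomials $Y_i^{j-l}\beta_i(\tau)^l$. By two interpolations it is a combination of the powers $(Y_i+\theta\beta_i(\tau))^j$, with integers $0\le\theta\le R$ and $0\le\tau\le R^2$. These are $j^{th}$ powers of one fixed list of $R^{O(1)}$ linear polynomials. Lemma 6, with $R$ in place of $p$ and $F=[\exp\sum_{j\le R}x_j]_r$, gives a formula of size $s=L(R)^{O(1)}\le R^{O(\log R)}$.

Brent's balancing$^7$ reduces the depth to $O(\log s)$ at polynomial cost in size. It writes the formula as $AG+B$, where $G$ is a subformula of size between $s/3$ and $2s/3$, $A$ is the product of the factors multiplying $G$ on its path to the root, and $B$ results from setting $G=0$. All three are homogeneous, so the recursion preserves homogeneity. ∎

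## PRODUCTS OVER WINDOWS

From now on $p$ exceeds a sufficiently large absolute constant. Let $f$ have scale $K$, and let $N$ be a power of 2 with $256\le N\le p$. For integers $N\le I<2N$, the *window* $f_I$ is the part of $f$ lying in $[IK/N,(I+1)K/N)$.

**Lemma 8.** *Let $t=N^{54}$. Let $\Gamma_I\in\mathbb Q[u]$ have degree at most $m$ and satisfy $\Gamma_I\equiv1\pmod{u^{4t}}$. Then*

$$\Big|\prod_I\Gamma_I(f_I)\Big|\le p^{O(1+\log m/\log N)}L(N^2)^{O(1)} .$$

*Proof.* Assume $m\ge4t$, and discard windows that are zero. By Lemma 4, all $|f_I^k|$ with $k\le m$ are at most some $\lambda=p^{O(1+\log m/\log N)}$. By splitting the product into 64 subproducts, we may assume that it has at most $N/64$ factors.

*Step 1: two distinguished windows.* For any ordering of the factors,

$$\prod_I\Gamma_I(f_I)=1+\sum_I\big(\Gamma_I(f_I)-1\big)\prod_{J\text{ after }I}\Gamma_J(f_J).\tag{6}$$

Consider one summand, with index $I_0$. Define the *level* of an index $I$ as the largest power of two $Q\ge2$ for which there are positive integers $q,a$ with

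$$2(q+a)\le|qI-aI_0|\le N/Q .\tag{7}$$

If there is no such $Q$, the level is 1. In particular $I_0$ has level 1.

At most $240Q^2$ indices have level at most $Q$. Indeed, Dirichlet's approximation theorem gives $1\le q\le4Q$ and an integer $a$ with $|qI-aI_0|\le I_0/(4Q)\le N/(2Q)$, which forces $1\le a\le2q$. If the level is at most $Q$, the left inequality in Eq. (7) must fail, so $|I-aI_0/q|<6$. This leaves at most $12\sum_{q\le4Q}2q\le240Q^2$ indices.

Apply Eq. (6) again to the factors after $I_0$, now ordered by decreasing level. Terms involving at most one window are bounded by Lemma 4. Each of the at most $N^2$ other terms has a second distinguished index $I$, of level $Q$ say, and has the form

$$\kappa F,\qquad\kappa=f_{I_0}^t f_I^t,\qquad F=\prod_{J\in\mathcal J}\Gamma_J(f_J).$$

Here the $\Gamma_J$ are new polynomials of degree at most $m$, all weights of $\kappa F$ are at least $8tK$, and

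$$\rho=\#\mathcal J\le\min(N/64,\ 240Q^2).$$

If $\log_2Q\le\sqrt{\log_2p}$, Lemma 5 gives $|\kappa F|\lesssim\lambda$. Assume therefore that $\log_2Q>\sqrt{\log_2p}$.

*Step 2: passage to the polynomials $\Pi_r$.* Fix a weight $w$ with $8tK\le w\le p$. The weights of $\kappa$ are less than $w/2$. By Eq. (5) with $y=w/2$, it suffices to express $[\kappa g^MF]_w$, where $g$ is a window, $M=\lceil w/(4\rho K)\rceil\le m$, and $F$ has the same shape as before. Put

$$D=\Big\lfloor\frac{w}{32\rho^2}\Big\rfloor\ge2KN,\qquad b_J=\Big\lfloor\frac{DN}{(J+1)K}\Big\rfloor\le M,\qquad Y_J=f_J^{\,b_J}.$$

Then $Y_J$ lies in $[D-2D/N,D]$. Write $\Gamma_J(f_J)=1+\sum_aY_J^aB_{Ja}$, where $B_{Ja}$ is a polynomial in $f_J$ of degree less than $b_J$ and hence lies in $[0,D]$. Thus $F=\sum_r\Pi_r(Y,B)$.

A monomial of $\Pi_r$ contains at most $\rho$ of the $B$'s. Its weights therefore fall short of $rD$ by at most $\rho D+2rD/N$. So only those $r$ with $rD\le3w$ contribute to weight $w$. For them

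$$r\le192\rho^2\le\min(N^2,Q^5),\qquad\rho D+\frac{2rD}{N}\le\frac{w}{32\rho}+\frac{6w}{N}\le\frac{w}{8\rho}.\tag{8}$$

The term $r=0$ is trivial. For $r\ge1$, replace each argument $X$ of $\Pi_r$ by $\sum_a[X]_aW_{D-a}(\tau)$, using Lemma 2 for $g$. By Eq. (8), the resulting polynomial $\sum_k\Phi_k\tau^k$ has degree at most $w/(8\rho K)+r\le M$. Hence

$$g^M\Pi_r(Y,B)=\sum_kg^{M-k}\Phi_k .$$

By interpolation, it now suffices to bound $|\kappa\,\Pi_r(X)|$ when every argument $X$ lies in $[D,D+2K]$ and satisfies $|X|\lesssim\lambda$.

*Step 3: removal of the remaining differences of weight.* Take the formula for $\Pi_r$ given by Lemma 7 with $R=N^2$. It has size $s=L(N^2)^{O(1)}$ and depth $h=O(\log^2p)$. Since $p$ is large, $Q\ge64h^2$.

Take $q,a$ from Eq. (7). Let $U$ be the heavier and $V$ the lighter of $f_I^q$ and $f_{I_0}^a$. Both lie in one interval of length $\delta=2K/Q$. If $\mu_0$ is the largest weight of $V$, all weights of $U$ are at least $\mu_0+K/N$. So Lemma 3 applies to every $\mu\in[\mu_0,\mu_0+K/N]$. Put

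$$n_i=N^{5i+3},\qquad\kappa_i=f_{I_0}(UV)^{rn_i},\qquad X^{(i)}=\kappa_0\cdots\kappa_{i-1}X,\qquad\Delta_i=N^{5i+1}K .$$

Since $q+a\le N$, the element $\kappa_i$ is a product of at most $2N^{5i+6}$ windows. By induction, all the arguments $X^{(i)}$ lie in a common interval $[D_i,D_i+\Delta_i]$. Moreover $(\kappa_0\cdots\kappa_9)^r$ is a product of at most $t$ windows, so it divides $\kappa$.

**Claim.** For $0\le i\le10$, every subformula $G$ of degree at most $Q^{i/2}$ satisfies $|G(X^{(i)})|\lesssim s^{i+1}\lambda$.

For $i=0$, $G$ is a combination of at most $s$ arguments. Assume the claim for some $i\le9$, and let $G$ have degree $d\le Q^{(i+1)/2}$. Write $G=\psi(H_1,H_2,\dots)$, where the $H_l$ are the maximal subformulas of $G$ of degree at most $Q^{i/2}$. Let $a_l$ be the degree of $H_l$.

Every monomial of $\psi$ contains at most $2h\sqrt Q$ of the $H_l$. To see this, keep one input of each sum gate. The surviving gates of degree above $Q^{i/2}$, if there are any, form a tree whose lowest nodes have degrees adding up to at most $d$. That tree has at most $\sqrt Q$ lowest nodes, hence at most $h\sqrt Q$ nodes, and each node has two inputs.

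The element $Z_l=H_l(X^{(i)})$ lies in $[a_lD_i,a_l(D_i+\Delta_i)]$. Put $c=\lceil D_i+\Delta_i+n_i\mu_0+\delta\rceil$. For each weight $\omega$ of $Z_l$, define $\mu$ by

$$\omega+a_ln_i\mu=a_lc-\delta .$$

Then $0\le n_i(\mu-\mu_0)\le\Delta_i+\delta+1\le n_iK/N$, so Lemma 3 applies to $\mu$. Using this $\mu$ in the term indexed by $\omega$, set

$$Z_l(\tau)=\sum_\omega[Z_l]_\omega\,T_{a_ln_i}(\tau).$$

By Lemma 3, $Z_l(\tau)$ lies in $[a_lc-2\delta,a_lc]$, and $Z_l(V/U)=V^{a_ln_i}Z_l$. For rational $\tau$ we also have $|Z_l(\tau)|\lesssim s^{i+1}\lambda$.

The formula $\psi$ is homogeneous of weight $dc$ when $H_l$ is given weight $a_lc$. The weights of $\Psi(\tau)=\psi(Z(\tau))$ fall short of $dc$ by at most $4\delta h\sqrt Q=8hK/\sqrt Q\le K$. Lemma 1 gives $|f_{I_0}\Psi(\tau)|\lesssim s^{i+2}\lambda$.

Write $\Psi(\tau)=\sum_{k\le dn_i}\Psi_k\tau^k$. Evaluation at $\tau=V/U$ yields

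$$f_{I_0}(UV)^{dn_i}\,G(X^{(i)})=\sum_kU^{dn_i-k}V^k\cdot f_{I_0}\Psi_k .\tag{9}$$

Finally, $G(X^{(i+1)})=\kappa_i^dG(X^{(i)})$ is the left side of Eq. (9) times powers of $f_{I_0}$ and $f_I$ with exponents at most $t$. This proves the claim.

As $r\le Q^5$, the claim for $i=10$ covers $\Pi_r(X^{(10)})=(\kappa_0\cdots\kappa_9)^r\Pi_r(X)$. Multiplying by the rest of $\kappa$ gives $|\kappa\,\Pi_r(X)|\lesssim s^{11}\lambda$. ∎

## $p^{th}$ CHERN FORM

*Proof of Theorem 1.* Let $0<\varepsilon\le1/4$ be fixed below, and let $p$ be large in terms of $\varepsilon$. Put $N_j=2^{2^j}$ for $3\le j\le S$, where $S$ is the largest index with $N_S\le p^\varepsilon$. Then

$$N_S>p^{\varepsilon/2},\qquad S=O(\log\log p),\qquad\prod_jN_j\le p .$$

Write $\Lambda=L(\lfloor p^{2\varepsilon}\rfloor)$.

First let $f$ have scale $K$. Let $\epsilon_j(u)=\sum_{k<4N_j^{54}}u^k/k!$. Using the windows for $N=N_j$, put

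$$E_j=\prod_I\epsilon_j(f_I),\qquad H_j=\prod_I\frac{\exp f_I}{\epsilon_j(f_I)} .$$

Then $\exp f=E_SH_S$ and $E_j=E_{j-1}H_{j-1}H_j^{-1}$. The ordinary degree of $E_j$ in the $x$'s is less than $m_j=4N_j^{55}$. The univariate series occurring in $H_j$ and $H_j^{-1}$ are congruent to 1 modulo $u^{4N_j^{54}}$.

Let $G_j$ be $H_{j-1}H_j^{-1}$ with every univariate series truncated at degree $m_j$. Let $H$ be $H_S$ with every series truncated at degree $p$. Lemma 8 gives

$$|G_j|\lesssim\Lambda^{O(1)},\qquad|H|\le p^{O(1/\varepsilon)}\Lambda^{O(1)} .$$

Also $|E_3|\lesssim1$, because $E_3$ is a polynomial of bounded degree in 256 windows.

Now $E_j$ is the part of $E_{j-1}G_j$ of ordinary degree less than $m_j$, and $E_{j-1}G_j$ has degree $N_j^{O(1)}$. So $E_j$ is a combination of $N_j^{O(1)}$ copies of $E_{j-1}G_j$, in each of which $f$ is multiplied by a rational number. Hence, up to weight $p$, $\exp f$ is a combination of $\prod_jN_j^{O(1)}=p^{O(1)}$ products

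$$E_3\,G_4\cdots G_S\,H ,\tag{10}$$

with $f$ rescaled in each factor.

Cut each factor of Eq. (10) into pieces by rounding its weights up to multiples of $\lfloor K/S\rfloor+1$. The factor with index $j$ has weights at most $KN_j^{O(1)}$, so it has at most $SN_j^{O(1)}$ pieces. At most $p+1$ pieces of $H$ matter. Eq. (10) thus expands into $S^Sp^{O(1)}=p^{O(1)}$ products of pieces, each with total rounding at most $K$.

Apply Lemma 1 to each of these products, with the linear element $f^*=\sum_aa[f]_a$. Since $w[\exp f]_w=[f^*\exp f]_w$, the result is

$$|\exp f|\le p^{O(1/\varepsilon)}\Lambda^{A},$$

where $A\ge1$ is an absolute constant that does not depend on $\varepsilon$. Interpolation in $\exp(\tau f)$ gives a bound of the same form for every $|f^k|$.

Up to weight $p$, an arbitrary linear $f$ is a sum of $\rho\le1+\log_2p$ linear elements, of scales $1,2,4,\dots$, and $\exp f$ is the product of their exponentials. Since $\rho^{O(\log\rho)}\lesssim1$, Lemma 5 gives

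$$L(p)\le p^{O(1/\varepsilon)}\,L(\lfloor p^{2\varepsilon}\rfloor)^{A}.\tag{11}$$

Take $\varepsilon=1/(4A)$. Then there are absolute constants $B$ and $p_0$ such that Eq. (11) holds for $p\ge p_0$ with first factor $p^B$. Choose $C\ge2B$ so large that $L(p)\le p^C$ for $2\le p<p_0$. By induction, $L(p)\le p^{B+C/2}\le p^C$ for all $p\ge2$. ∎

*Proof of Theorem 2.* A flat expression is a homogeneous formula in the $x_j$. Locally there are connections with curvature $\operatorname{diag}(\xi_1,\dots,\xi_{2p})\,\omega$, where the $\xi_i$ are arbitrary constants and $\omega$ is a symplectic form in dimension $2p$. The first $p$ power sums of the $\xi_i$ are algebraically independent. So the formula must equal the bracket in Eq. (1) as a polynomial.

Put $k=\lfloor\log_2p/\log_2\log_2p\rfloor$ and $\theta=2^k/p<1$. Let $F$ be homogeneous of positive weight at most $p$. Let $\nu_j(F)$ be $p^{1-j}$ times the number of ordered tuples $(a_1,\dots,a_j)$ for which $x_{a_1}\cdots x_{a_j}$ occurs in $F$. Then $\nu_j\le1$, and $\nu_j$ is subadditive. For $2\le j\le k$,

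$$\nu_j(FG)\le\frac1p\sum_{0<l<j}\binom jl\nu_l(F)\,\nu_{j-l}(G)\le\theta\max_{j/2\le l<j}\max\big(\nu_l(F),\nu_l(G)\big).$$

By induction, a formula of size $s$ has $\nu_j\le s\,\theta^{\log_2j}$ for all $j\le k$. Every monomial of weight $p$ occurs in Eq. (1), so there $\nu_k=\binom{p-1}{k-1}p^{1-k}\ge k^{-k}\ge1/p$. Hence

$$s\ge p^{-1}(p/2^k)^{\log_2k}=p^{(1-o(1))\log_2\log_2p}.\qquad∎$$

## CONCLUDING REMARK

Two small checks can be made by hand. For $p=14$, multiplying the bracket in Eq. (1) by $14!$ gives $\operatorname{tr}^2(\Omega^7)$ the factor $14!/(2\cdot7^2)=889{,}574{,}400$ and $\operatorname{tr}^7(\Omega^2)$ the factor $-14!/(2^7\,7!)=-135{,}135$, in agreement with Ref. 2. The simplest instance of Lemma 1 is

$$x_j\,[(x_1+x_2)^2]_3=\tfrac12\operatorname{Tr}\Big(z^{j-1}\big((x_2+zx_1)^2-(x_2-zx_1)^2\big)\Big)=2x_jx_1x_2 .$$

Theorem 1 concerns growth in $p$. The exponent produced by the proof is very large, and the construction does not shorten the expression for $p=14$ itself. The least admissible exponent, and the true length of the shortest flat expression, remain open.

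---

1. C. C. Briggs, "General Expressions for Chern Forms Up to the 13th Order in Curvature," arXiv:gr-qc/9905004 (1999).
2. C. C. Briggs, "A General Expression for the 14th Chern Form," arXiv preprint (May 1999).
3. P. Hrubeš and A. Yehudayoff, "Homogeneous formulas and symmetric polynomials," *Comput. Complexity* **20** (2011) 559–578; arXiv:0907.2621. See Theorems 1 and 2 and the second closing question.
4. N. Nisan and A. Wigderson, "Lower bounds on arithmetic circuits via partial derivatives," *Comput. Complexity* **6** (1996/97) 217–234.
5. M. Bläser, R. Curticapean, S. Dutta and G. Jindal, "When Are Monomial Symmetric Polynomials Hard?," arXiv:2610.25181 (2026).
6. H. Fournier, N. Limaye, S. Srinivasan and S. Tavenas, "On the Power of Homogeneous Algebraic Formulas," ECCC Report TR23-191 (2023).
7. R. P. Brent, "The parallel evaluation of general arithmetic expressions," *J. ACM* **21** (1974) 201–206.
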